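\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}

\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}

\title{Derived Equivalences and $2$-Adic Lifts of Tame Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that two blocks with dihedral, semidihedral or generalized quaternion defect groups are Morita equivalent over a $2$-adic ring $\OO$ as soon as they are Morita equivalent over its residue field, and that they are derived equivalent over $\OO$ if and only if their fusion systems are isomorphic. For blocks with two simple modules we compute the basic orders and the scalars left open in Erdmann's classification. These results do not use the classification of finite simple groups.
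\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic two and $\OO$ its ring of Witt vectors. A block $B$ of a group ring $\OO G$ is a lift of the $k$-algebra $\ov B=B/2B$, and we ask whether it is the only lift that is again a block. In general it is not: there are non-isomorphic $2$-groups with isomorphic group algebras over $k$ \cite{GMR}, whereas the $2$-adic group ring of a $2$-group determines the group \cite{RS}. Here we treat the \emph{tame} blocks, by which we mean those with dihedral, semidihedral or generalized quaternion defect groups of order at least $8$. For these, Erdmann \cite{Erd} described $\ov B$ by quivers and relations, up to certain scalars in the case of two simple modules.

Eisele \cite{E12} showed that lifting problems can be moved along derived equivalences, and applied this to dihedral defect groups and two simple modules. He proved that the scalar is zero in that case, and that two such blocks with Morita equivalent reductions are Morita equivalent provided their centers agree. We remove the condition on the centers and both restrictions on the block. Theorem \ref{main} says that two tame blocks are
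\begin{itemize}
\item Morita equivalent over $\OO$ if and only if they are Morita equivalent over $k$;
\item derived equivalent over $\OO$ if and only if they are derived equivalent over $k$, and if and only if their fusion systems are isomorphic.
\end{itemize}
With two simple modules, each fusion system allows at most two Morita equivalence classes, and the decomposition matrix tells them apart. We construct the orders in Theorem \ref{two} and Corollary \ref{twoMorita}, and determine all the scalars in Theorem \ref{scalars}.

The main difficulty is that the center, the decomposition matrix and the symmetrizing form $T$ do not always determine a lift (Remark \ref{family}). We therefore use one more invariant, the function $h\mapsto T(h^2)$ modulo $2$. On a block it depends only on the character values of $h$, and it is preserved by derived equivalences. The columns of the generalized decomposition matrix are the character values of products $gi$ of a $2$-element and an idempotent commuting with it, and such a product is easy to square. For two simple modules, linear algebra leaves one parameter in the order, and squaring along one column fixes it. The function is a form of K\"ulshammer's power map \cite{Kul}. Its derived invariance over $k$ is due to Zimmermann \cite{Zim}, and it was used in \cite{HZ} to separate algebras with different scalars.

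Several cases have been studied since \cite{E12}. For quaternion defect groups and three simple modules, the statement on Morita equivalences is due to Eisele \cite{E16}, who used the perfect isometries of \cite{CP}. From his paper we take the idea of recovering endomorphism rings of projectives as projections of the center. For three simple modules and a prescribed center, uniqueness of lifts is proved in \cite{EDiss} in the dihedral case and in \cite{Lange} in the semidihedral case; we rely on the account of these theses in \cite[\S3]{EEKLS}. Using the classification of finite simple groups, Macgregor \cite{Mac} found the decomposition matrices of semidihedral blocks with two simple modules, leaving two possible algebras for each. Also using the classification, Eaton, Eisele, Kessar, Linckelmann and Schaeffer Fry \cite{EEKLS} gave a possibly redundant list of the quaternion blocks over $\OO$ and showed that their scalar can be taken in $\mathbb F_2$. They record the semidihedral case with two simple modules as open over $\OO$, and they leave open whether every quaternion block is Morita equivalent to a principal block. Corollary \ref{principal} shows that it is. Finiteness of the number of Morita equivalence classes over $\OO$ has been announced for every defect group \cite{OAI}, but finiteness does not identify the classes.

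We do not decide which of Erdmann's semidihedral algebras with three simple modules occur as blocks (see \cite{Mac}), and we make no claim about source algebras.

\section{Foundations and Notation}

Let $K$ be the field of fractions of $\OO$, let $\ov K$ be an algebraic closure, and let $\nu$ be its valuation with $\nu(2)=1$. We often use that $\nu(K^\times)=\Z$ and that a rational number of valuation zero is congruent to $1$ modulo $2$. An \emph{order} is an $\OO$-algebra $\Lambda$ that is free of finite rank and has semisimple $K$-span $K\Lambda$. Finite extensions of $K$ have trivial Brauer group, so $K\Lambda$ is a product of matrix algebras over fields. We put $\ov\Lambda=\Lambda/2\Lambda$. Modules are right modules, paths are composed from left to right, and equivalences are linear.

\begin{notation}
Let $X$ be the set of irreducible characters of $\ov K\otimes\Lambda$. For a Galois stable subset $Y\subseteq X$, let $E_Y$ be the algebra of $\operatorname{Gal}(\ov K/K)$-equivariant functions $X\to\ov K$ that vanish outside $Y$. Thus $E_X$ is the center of $K\Lambda$. We write $\one_\chi$ for the indicator function of $\chi$, and put
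\[
\tr(h)=(\chi(h))_{\chi\in X}\in E_X,\qquad H(\Lambda)=\tr(\Lambda).
\]
If $\Lambda$ is basic, we fix a decomposition $1=\sum e_i$ into primitive orthogonal idempotents and put $R_i=e_i\Lambda e_i$ and $P_i=e_i\Lambda$. The functions $\Phi_i=\tr(e_i)$ are the columns of the decomposition matrix, and $X_i$ denotes the support of $\Phi_i$. The ring $R_i$ is commutative exactly when $\Phi_i$ has entries $0$ and $1$. In that case we identify $R_i$ with $\tr(R_i)\subseteq E_{X_i}$.

A unit $u\in E_X$ is a \emph{symmetrizing element} if $\Lambda$ is self-dual for the form $(h,h')\mapsto T(hh')$, where $T=\sum u_\chi\chi$. We then put $\langle v,v'\rangle=\sum u_\chi v_\chi v'_\chi$. For a full lattice $L\subset E_Y$, let $L^\sharp\subset E_Y$ be its dual, and let $\vol(L)$ be twice the valuation of the determinant of the values of a basis. If $L=L^\sharp$, then $\vol(L)=-\sum_{\chi\in Y}\nu(u_\chi)$.
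\end{notation}

We use without comment that the dual of the projection of a lattice to an orthogonal summand is the intersection of the dual lattice with that summand.

\begin{lemma}\label{dual}
Let $\Lambda$ be a basic order with a symmetrizing element, center $Z$ and $H=H(\Lambda)$.
\begin{enumerate}
\item[(i)] $Z=H^\sharp$.
\item[(ii)] $e_j\Lambda e_i$ is the dual of $e_i\Lambda e_j$, and equals $\{h\in e_jK\Lambda e_i : h\,e_i\Lambda e_j\subseteq R_j\}$.
\item[(iii)] If $R_i$ is commutative, then $R_i=Ze_i$ if and only if $R_i=H\cap E_{X_i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A central element $c$ of $K\Lambda$ lies in $\Lambda$ if and only if $T(c\Lambda)=\langle c,H\rangle$ lies in $\OO$. This gives (i), and (ii) follows from the Peirce decomposition. Finally, $R_i$ is self-dual and $(Ze_i)^\sharp=H\cap E_{X_i}$.
\end{proof}

\begin{thm}[{Rickard \cite{Ric}, Eisele \cite[\S\S3--4]{E12}}]\label{transfer}
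Let $\Gamma$ be an order with symmetrizing element $u$. Reduction modulo $2$ is a bijection between the isomorphism classes of tilting complexes over $\Gamma$ and over $\ov\Gamma$. If $U$ is a tilting complex over $\Gamma$, then $\Lambda=\End(U)$ is an order and $\ov\Lambda=\End(\ov U)$. The natural isomorphism $Z(\Gamma)\cong Z(\Lambda)$ identifies the characters of $\Gamma$ and $\Lambda$. Each $\chi$ occurs in the homology of $\ov K\otimes U$ in exactly one degree $j$. With $\delta_\chi=(-1)^j$, the function $\delta u$ is a symmetrizing element for $\Lambda$.
\end{thm}

If such a $\Lambda$ is basic, we call it a \emph{tilt} of $\Gamma$.

\begin{remark}\label{mutation}
Let $\Lambda$ be a basic symmetric order, and let $Q\to P_i$ be a minimal right approximation by sums of the other $P_j$. The complex $[Q\to P_i]\oplus\bigoplus_{j\ne i}P_j[1]$ reduces to the corresponding complex over $\ov\Lambda$, which is tilting since $\ov\Lambda$ is symmetric \cite{AI}. So it defines a tilt $\mu_i^-\Lambda$, whose idempotents inherit a numbering. Left approximations define $\mu_i^+\Lambda$. These \emph{mutations} commute with reduction modulo $2$, and they are mutually inverse up to isomorphisms that preserve the numbering \cite{AI}.
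\end{remark}

\section{Traces and Squares under Derived Equivalences}

Let $B$ be a block of $\OO G$, with symmetrizing element $(\chi(1)/|G|)_\chi$ and form $T_B$. For a $B$-subsection $(g,b_g)$ and an irreducible Brauer character $\varphi$ of $b_g$, let $d^g_\varphi\in E_X$ be the column of generalized decomposition numbers. We omit $\varphi$ if it is unique. For the standard Hermitian product $(\ ,\ )$, columns of non-conjugate subsections are orthogonal, and the Gram matrix of the columns of $(g,b_g)$ is the Cartan matrix of $b_g$. Moreover
\[
d^g_\varphi=\tr(g\,i\,1_B),
\]
where $i$ is a primitive idempotent of $\OO C_G(g)$ belonging to $\varphi$ \cite[\S43]{The}.

\begin{lemma}\label{basis}
The map $\tr$ induces an isomorphism $B/[B,B]\cong H(B)$. The columns $d^g_\varphi$, for subsections up to conjugacy, form an $\OO$-basis of $H(B)$.
\end{lemma}
\begin{proof}
The module $\OO G/[\OO G,\OO G]$ is free on the conjugacy classes, so characters separate its elements. An element of odd order in $C_G(g)$ is an $\OO$-combination of idempotents of $\OO C_G(g)$. Hence the products $gi$, with $g$ a $2$-element, span this module. Now multiply by $1_B$ and use Brauer's second main theorem and orthogonality.
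\end{proof}

\begin{prop}\label{squares}
Let $\Lambda$ be a tilt of $B$, with signs $\delta$ and form $T$ as in Theorem \ref{transfer}.
\begin{enumerate}
\item[(i)] $H(\Lambda)=\delta H(B)$. The $\Z$-span of the $\Phi_i$ is the $\Z$-span of the $\delta d^1_\varphi$.
\item[(ii)] If $h\in\Lambda$ and $b\in B$ satisfy $\tr(h)=\delta\tr(b)$, then $T(h^2)\equiv T_B(b^2)\pmod 2$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\Lambda=\End(U)$. The first claim in (i) follows from Lemma \ref{dual}(i), since the centers agree. The second holds because the indecomposable summands of $U$ give a basis of $K_0(B)$.

For (ii), put $q(b)=T_B(b^2)\bmod 2$. Since $T_B$ is symmetric, $q$ is additive and vanishes on commutators. So it is a function on $B/[B,B]$. If $F=(b_{ij})$ is a square matrix over $B$, then
\[
T_B(\operatorname{Trace}F^2)=\sum_{i,j}T_B(b_{ij}b_{ji})\equiv\sum_iT_B(b_{ii}^2)\equiv q(\operatorname{Trace}F)\pmod 2 .
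\]
Represent $h$ by a chain map, and write its components as matrices $F_j$ over $B$. Let $\str(h)$ be the class of $\sum(-1)^j\operatorname{Trace}F_j$ in $B/[B,B]$. Passing to homology gives $\tr(\str h)=\delta\tr(h)$, and likewise for $h^2$. So $\str(h)$ is the class of $b$, by Lemma \ref{basis}, and $T(h^2)=T_B(\str(h^2))\equiv q(\str h)=q(b)$.
\end{proof}

When working in a tilt we absorb the signs, writing $d^g$ for $\delta d^g$ and $u_\chi$ for $\delta_\chi\chi(1)/|G|$. The orthogonality relations are unchanged. The function $u$ is a rational combination of the $\Phi_i$. If $B$ has defect $n$, then $\chi$ has height $\nu(u_\chi)+n$.

\section{$2$-Blocks of Tame Representation Type}

Fix a tame block $B$ with defect group $D$ of order $2^n=4s$, fusion system $\F$, and $\ell(B)$ simple modules. Let $\langle x\rangle$ be a cyclic subgroup of index two in $D$, and put $z=x^s$. Elements outside $\langle x\rangle$ conjugate $x$ to $x^\iota$, where $\iota=s-1$ if $D$ is semidihedral and $\iota=-1$ otherwise. These elements form two conjugacy classes of $D$. We call such a class \emph{fused} if it is $\F$-conjugate into $\langle x\rangle$. Let $r$ be the number of fused classes that consist of elements of order $4$.

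\subsection{Generalities}

\begin{thm}[{Brauer \cite{Bra}, Olsson \cite{Ols}; see also \cite[Ch.~8]{Sam}}]\label{BO}\leavevmode
\begin{enumerate}
\item[(i)] There are $\ell(B)-1$ fused classes, and $\F$ is determined up to isomorphism by $D$, $\ell(B)$ and $r$. If $\ell(B)=1$, then $B$ is nilpotent.
\item[(ii)] $B$ has $s+3+r$ characters: four of height zero, $s-1$ of height one, and $r$ further ones of height $n-2$.
\item[(iii)] Up to conjugacy, the subsections $(g,b_g)$ correspond to $1$, to $z$, to the $s-1$ classes of $D$ in $\langle x\rangle\setminus\langle z\rangle$, and to the unfused classes. For the last two kinds, $b_g$ has Cartan matrix $(2s)$ and $(4)$ respectively. The block $b_z$ has defect group $D$, and its fused classes are the $r$ fused classes of elements of order $4$.
\end{enumerate}
\end{thm}

We also use that $\nu(d^g_\chi)=0$ whenever $\chi$ has height zero and $\ell(b_g)=1$; see \cite{Bro} or \cite[Proposition 1.36]{Sam}.

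\begin{thm}[{Erdmann \cite{Erd}; see the tables in \cite[\S4]{Ble}}]\label{Erdmann}\leavevmode
\begin{enumerate}
\item[(i)] $\ov B$ is an algebra of dihedral, semidihedral or quaternion type, according to the type of $D$. Each type is closed under derived equivalence \cite[Proposition 2.1]{ZZ}.
\item[(ii)] The quiver of such an algebra with two simple modules consists of arrows $\beta:0\to1$ and $\gamma:1\to0$, a loop $\alpha$ at $0$, and possibly a loop $\eta$ at $1$.
\item[(iii)] If $\ell(B)=2$, the rows of the decomposition matrix of $B$ have one of the following shapes. The $\chi_i$ have height zero, the $\omega$ height one, and $\psi$ height $n-2$.
\[
\begin{array}{c|cccc}
&\chi_1,\chi_2&\chi_3,\chi_4&\omega\ (s-1\text{ times})&\psi\ (r\text{ times})\\\hline
\mathrm{I}&(1,0)&(1,1)&(0,1)&(2,1)\\
\mathrm{II}&(1,0)&(1,1)&(2,1)&(0,1)\\
\mathrm{III}&(1,0)&(0,1)&(1,1)&r=0
\end{array}
\]
For shape {\rm II} there is no loop $\eta$, and $\alpha^2$ lies in the ideal generated by $\beta\gamma$.
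\end{enumerate}
\end{thm}

In each shape the Cartan determinant is $2^{n+r}$. Shape III belongs to the algebras called $SD(2B)_4$ in \cite{Ble}; we will see that it does not occur.

\begin{thm}[{Linckelmann \cite{Lin}, Holm \cite{Holm97,Holm99}; see \cite[\S3.1]{ZZ}}]\label{Holm}
If $\ell(B)=3$, then $\ov B$ is derived equivalent to $D(3K)^{s,1,1}$, $SD(3K)^{s,2,1}$ or $Q(3K)^{s,2,2}$, according as $D$ is dihedral, semidihedral or quaternion, that is, as $r=0$, $1$ or $2$.
\end{thm}

\begin{thm}[Eisele, Janssens, Raedschelders \cite{EJR}]\label{connected}
Every basic tilting complex over a basic algebra of dihedral, semidihedral or quaternion type arises from the algebra by iterated mutation.
\end{thm}

Let $\zeta$ be a primitive $2s$-th root of unity, and put
\[
\Sigma=\{\zeta^m+\zeta^{\iota m}:m\in\Z\},\qquad \Sigma^\circ=\Sigma\setminus\{0,2,-2\},\qquad f(Y)=\prod_{\sigma\in\Sigma}(Y-\sigma)\in\Z[Y].
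\]

\begin{lemma}\label{Sigma}
The set $\Sigma$ has $s+1$ elements. The set $\Sigma^\circ$ consists of one Galois orbit of $2^j$ elements of valuation $2^{-j}$ for each $1\le j\le n-3$, and each orbit is closed under negation. In particular $f\equiv Y^{s+1}\pmod 2$. We have $\nu(f'(\pm2))=n$, and $\nu(f'(\sigma))=n-1$ for the other $\sigma\in\Sigma$.
\end{lemma}
\begin{proof}
If $\iota=-1$, the orbits are well known, and $f(\xi+\xi^{-1})=(\xi-\xi^{-1})(\xi^s-\xi^{-s})$. This gives $f'(\pm2)=4s$ and $f'(\sigma)=\pm2s$. Passing to $\iota=s-1$ multiplies the largest orbit by $\sqrt{-1}$ and leaves the rest of $\Sigma$ alone. That orbit has smaller valuation than all other elements, so no difference of two elements changes its valuation.
\end{proof}

The next computation follows Brauer's method \cite{Bra}.

\begin{lemma}\label{column}
In any tilt of $B$ there is a Galois equivariant injection $\Sigma^\circ\to X$, $\sigma\mapsto\omega_\sigma$, such that
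\[
d^x=a_0+\sum_{\sigma\in\Sigma^\circ}\sigma\,\one_{\omega_\sigma},
\]
where $a_0$ is $\pm1$ on the characters of height zero and $0$ elsewhere. A rational column orthogonal to $d^x$ is orthogonal to $a_0$.
\end{lemma}
\begin{proof}
Write $d^x=\sum_{m=0}^{s-1}a_m\zeta^m$ with $a_m\in\Z^X$, and put $a_{m+s}=-a_m$. For odd $j$, the column $d^{x^j}$ arises from $d^x$ by $\zeta\mapsto\zeta^j$. Hence
\[
a_m=\frac1s\sum_{j\in(\Z/2s)^\times}\zeta^{-jm}d^{x^j}.
\]
The product $(d^{x^j},d^{x^{j'}})$ is $2s$ if $j'\in\{j,\iota j\}$, and $0$ otherwise. Let $c(m)$ be $1$ for $m\equiv0$, be $-1$ for $m\equiv s$, and be $0$ for all other $m$ modulo $2s$. Then $a_{\iota m}=a_m$ and
\[
(a_m,a_{m'})=2c(m'-m)+2c(\iota m'-m).
\]
So $(a_0,a_0)=4$ and $a_{s/2}=0$. If $s/2\nmid m$, write $a_\sigma$ for $a_m$, where $\sigma=\zeta^m+\zeta^{\iota m}\in\Sigma^\circ$. These vectors have norm $2$, satisfy $a_{-\sigma}=-a_\sigma$, and are otherwise orthogonal. Also $d^x=a_0+\frac12\sum_{\Sigma^\circ}\sigma a_\sigma$, and $a_{\tau\sigma}(\tau\chi)=a_\sigma(\chi)$ for every Galois automorphism $\tau$.

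Some $\tau$ sends $\sigma$ to $-\sigma$. So $a_\sigma$ has one entry $1$, say at $\omega_\sigma$, and one entry $-1$, at $\omega_{-\sigma}$. Two such vectors with their entry $1$ in the same place have positive product. Hence $\sigma\mapsto\omega_\sigma$ is injective, and it is clearly equivariant.

As $\nu(\sigma)>0$, the vector $a_0$ is odd at the four characters of height zero, and it has norm $4$. Finally, a rational column takes equal values at the conjugate characters $\omega_\sigma$ and $\omega_{-\sigma}$, which gives the last claim.
\end{proof}

\subsection{Blocks with Two Simple Modules}

Assume $\ell(B)=2$. Let $t$ lie in the unfused class, and define $\eps\in\{0,1\}$ by $t^2=z^\eps$. The pair $(r,\eps)$ is $(0,0)$ for dihedral $D$, is $(0,1)$ or $(1,0)$ for semidihedral $D$, and is $(1,1)$ for quaternion $D$. We have $s\ge4$ unless $D$ is dihedral.

Let $\Lambda$ be a tilt of $B$ whose decomposition matrix has shape I or III, and put $H=H(\Lambda)$. Write $u_i$, $u_\omega$, $u_\psi$ for the values of $u$, so that $u_1=u_2$ and $u_3=u_4$. Put
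\[
S=\OO(1,1)+\OO(1,-1)\subset\OO\times\OO .
\]
This is the unique maximal local order in $K\times K$.

The column $d^t$ is integral, because $t$ has order at most $4$ and is conjugate to $t^{-1}$ in $D$. It has norm $4$, is odd on $\chi_1,\dots,\chi_4$, and is orthogonal to $\Phi_0$ and $\Phi_1$. After renumbering, it is therefore $(1,-1,1,-1)$ on $\chi_1,\dots,\chi_4$ and zero elsewhere.

Galois conjugate characters have the same decomposition numbers and the same entry in $d^t$. So the $\chi_i$ and $\psi$ are Galois fixed, and the $\omega_\sigma$ of Lemma \ref{column} are all but one of the characters $\omega$. Call the remaining one $\omega_0$. By orthogonality, $a_0=\pm(1,-1,-1,1)$. Form $d^t\mp d^x$ and replace $\sigma$ by $-\sigma$ if necessary. We find that $H$ contains the function $y$ with
\[
y_{\chi_1}=y_{\chi_2}=0,\qquad y_{\chi_3}=2,\qquad y_{\chi_4}=-2,\qquad y_{\omega_\sigma}=\sigma,\qquad y_\psi=0 .
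\]
If $r=1$, we also put $w=2\cdot\one_\psi+s\cdot\one_{\omega_0}$.

\begin{lemma}\label{R1}
We have $R_1=Z(\Lambda)e_1$. If $r=0$, then $R_1=\OO[y]$. If $r=1$, then $R_1=\OO[y]\oplus\OO w$, and $w$ also lies in $Z(\Lambda)$. Shape {\rm III} does not occur.
\end{lemma}
\begin{proof}
By Lemma \ref{basis} and orthogonality, $\vol(H)$ is the sum of the valuations of the Cartan determinants of the $b_g$. The block $b_z$ is nilpotent if $r=0$, and has the same fusion system as $B$ if $r=1$. So its Cartan determinant is $2^{n+r}$, and
\[
\vol(H)=2(n+r)+(s-1)(n-1)+2 .
\]
The projection of $H$ to $\{\chi_1,\chi_2\}$ is that of the local ring $R_0$, and it contains $(1,-1)$. So it is $S$, which has volume $2$. Hence $H\cap E_{X_1}$ has volume $2n+2r+(s-1)(n-1)$. This is also the volume of the self-dual lattice $R_1$ contained in it. Therefore $R_1=H\cap E_{X_1}$. It follows that $y\in R_1=Z(\Lambda)e_1$ and that $H=\OO\Phi_0+\OO d^t+R_1$.

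The values of $y$ on $X_1$ form the set $\Sigma$. Let $u'_\sigma$ be the sum of the $u_\chi$ over the $\chi\in X_1$ with $y_\chi=\sigma$. The Gram determinant of $1,y,\dots,y^s$ is $\pm\prod u'_\sigma f'(\sigma)$, which is a unit by Lemma \ref{Sigma}. So $\OO[y]$ is an orthogonal direct summand of $R_1$. If $r=0$, it is all of $R_1$.

If $r=1$, the complement is spanned by some $v$ supported on $\{\psi,\omega_0\}$, with $u_\psi v_\psi+u_\omega v_{\omega_0}=0$ and $\langle v,v\rangle$ a unit. We have $\nu(u_\psi)=-2$ and $\nu(u_\psi/u_\omega)=n-3>0$, so we may take $v_\psi=2$. Then $v_{\omega_0}$ is rational of valuation $n-2$, hence congruent to $s$ modulo $2s$. By self-duality $2s\one_{\omega_0}\in R_1$, so $w\in R_1$. The functional $h\mapsto h_\psi-h_{\omega_0}$ vanishes on $\OO[y]$ and has valuation $1$ on both $v$ and $w$. Hence $R_1=\OO[y]\oplus\OO w$. Since $\langle w,\Phi_0\rangle=4u_\psi$ and $\langle w,d^t\rangle=0$, we get $w\in H^\sharp=Z(\Lambda)$.

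The projection of $R_1$ to $\{\chi_3,\chi_4\}$ is $\OO(1,1)+\OO(2,-2)$, which does not contain the projection $(1,-1)$ of $d^t$. In shape III it would be the projection of $H$, a contradiction.
\end{proof}

From now on $\Lambda$ has shape I. The last paragraph of the proof shows that the projection of $R_0$ to $\{\chi_3,\chi_4\}$ is $S$.

\begin{lemma}\label{parity}
$T(e_0)\equiv1\pmod2$. If $h\in\Lambda$ and $\tr(h)=d^t$, then $T(h^2)\equiv1+\eps\pmod 2$.
\end{lemma}
\begin{proof}
We have $u_\omega=u_3-u_1$, and $u_\psi=u_1+u_3$ if $r=1$. For $r=1$ this gives $T(e_0)=4u_\psi$. For $r=0$ it gives $T(e_0)=2(u_1+u_3)$ and $T(e_1)=u_1+u_3+su_\omega$. Since $T(e_1)\in\OO$ and $\nu(su_\omega)=-1$, we get $\nu(u_1+u_3)=-1$. In both cases $T(e_0)$ is a rational unit.

Write $d^t=\delta\tr(ti1_B)$ with an idempotent $i\in\OO C_G(t)$. By Proposition \ref{squares},
\[
T(h^2)\equiv\sum_\chi u_\chi v_\chi\pmod 2,\qquad\text{where }v=\delta\tr(t^2i1_B).
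\]
If $t^2=z$, then $i\in\OO C_G(z)$, so $v$ is a combination of columns of subsections with first entry $z$. These are orthogonal to $u$, so the sum is $0$. If $t^2=1$, then $v\in\Z\Phi_0+\Z\Phi_1$, and $v\equiv d^t\equiv\Phi_0\pmod2$ because $t$ has eigenvalues $\pm1$. The columns $\Phi_0$ and $\Phi_1$ are independent modulo $2$. So the sum is congruent to $T(e_0)$.
\end{proof}

Put $M=e_0\Lambda e_1$ and $N=e_1\Lambda e_0$. We write elements of $KR_0$ in the coordinates $\chi_1,\dots,\chi_4,\psi$, the last being a $2\times2$ matrix. Elements of $KM$, $KN$ and $E_{\{\chi_3,\chi_4,\psi\}}$ are written in the coordinates $\chi_3,\chi_4,\psi$, the last being a column, a row and a scalar respectively. The coordinate $\psi$ is absent if $r=0$.

\begin{thm}\label{two}
For a suitable choice of matrix units in $K\Lambda$, the order $\Lambda$ is generated by $e_0$, the ring $R_1$ of Lemma \ref{R1}, and the following elements $a\in R_0$, $\beta\in M$, $\gamma\in N$:
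\begin{align*}
r=0:&& a&=(1,\,-1,\,1+\eps s,\,-1-\eps s),&\beta&=(1,1),&\gamma&=(2s,-2s);\\
r=1:&& a&=\left(1,-1,1,-1,\begin{bmatrix}0&(-1)^\eps\\1&0\end{bmatrix}\right),&
\beta&=\left(1,1,\begin{bmatrix}1\\0\end{bmatrix}\right),&
\gamma&=\left(s,-s,\begin{bmatrix}0&2\end{bmatrix}\right).
\end{align*}
In particular, up to an isomorphism fixing $e_0$ and $e_1$, it depends only on $D$ and $\F$.
\end{thm}
\begin{proof}
By Theorem \ref{Erdmann}(i) and (ii), $M$ and $N$ are cyclic bimodules. As $R_1=Z(\Lambda)e_1$, they are cyclic $R_0$-modules. Choose $\beta$ with $M=R_0\beta$. Let $I$ be the ideal of functions in $R_1$ that are supported on $X_0$. It is dual to the projection of $R_1$ to $X_0\cap X_1$. Since $H=\tr(R_0)+R_1$, we have
\begin{equation}\label{dt}
d^t\in\tr(R_0)+I .
\end{equation}

\emph{The case $r=0$.} We may take $\beta=(1,1)$, so that $M=S$. Dualizing gives
\[
N=S^\sharp=\OO(2s,-2s)+\OO(2s,2s),\qquad I=\OO g_1+\OO(2s,2s),\qquad g_1=(s,-s).
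\]
Also $R_0\cap E_{\{\chi_3,\chi_4\}}=S^\sharp=MN$. By \eqref{dt}, the ring $R_0$ contains
\[
a=(1,\,-1,\,1+\xi s,\,-1-\xi s)
\]
for some $\xi\in\OO$, and we may change $\xi$ by any multiple of $2$. Then $R_0=\OO e_0+\OO a+MN$. Regard $g_1$ as an element of $R_1$. The element $h=a-\xi g_1$ of $\Lambda$ has $\tr(h)=d^t$, and
\[
T(h^2)=T(a^2)+\xi^2T(g_1^2)=T(e_0)+4su_3(\xi+\xi^2s)\equiv1+\xi\pmod 2 .
\]
By Lemma \ref{parity} we may take $\xi=\eps$.

\emph{The case $r=1$.} The central element $\hat z=1-w$ is $1$ at the $\chi_i$ and $-1$ at $\psi$. Let $P=\OO[\hat ze_0]$, a local ring of rank two. A superscript $+$ denotes projection to the coordinates $\chi_i$, and a superscript $-$ denotes projection to $\psi$.

We first show that $M$ is free over $P$. The modules $M^+$ and $N^+$ are free of rank one over $S$. So is $M\cap KM^+$, since it is dual to $N^+$. It lies between $2M^+=(1+\hat z)M$ and $M^+$. It is not $M^+$, because a cyclic module over the local ring $R_0$ is indecomposable. The only ideal strictly between $2S$ and $S$ is $2\OO\times2\OO$, which is not free. So $M\cap KM^+=2M^+$.

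Hence $M^-/(M\cap KM^-)\cong M^+/2M^+$ has length two. This forces $M\cap KM^-=2M^-=(1-\hat z)M$, so that $M/(1-\hat z)M=M^+$. By Nakayama's lemma and a count of ranks,
\begin{equation}\label{Mfree}
M=P\beta\oplus Pa\beta\qquad\text{for every $a\in R_0$ with values $(1,-1)$ at $\chi_3,\chi_4$.}
\end{equation}

The projection of $R_1$ to $\{\chi_3,\chi_4,\psi\}$ is spanned by $(1,1,1)$, $(2,-2,0)$ and $(0,0,2)$. Its dual is
\[
I=\OO g_1+\OO g_2+\OO\hat zg_2,\qquad g_1=(s,-s,0),\qquad g_2=(s,s,2).
\]
Given $a$ as in \eqref{Mfree}, choose matrix units with $\beta^+=(1,1)$ such that $\beta^-$ and $(a\beta)^-$ are the standard basis of $K^2$. By Lemma \ref{dual}(ii), an element $h\in KN$ lies in $N$ if and only if $h\beta$ and $ha\beta$ lie in $I$. So $N$ contains $\gamma=(s,-s,[0\ 2])$ and $\gamma^*=(s,s,[2\ 0])$, and
\[
\gamma\beta=\gamma^*a\beta=g_1,\qquad\gamma a\beta=\gamma^*\beta=g_2 .
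\]
Thus $N\beta=I$. An element of $N$ with $h\beta=0$ is a multiple of $w\gamma$, so $N=\gamma P+\gamma^*P$.

It follows that $I=\tr(\beta N)\subseteq\tr(R_0)$. By \eqref{dt} we can therefore choose $a\in R_0$ with $\tr(a)=d^t$. Then $a^+=(1,-1,1,-1)$, and $a^-$ has trace zero, so its square is a scalar $\lambda$. Since $R_0$ is local, $\lambda\equiv1\pmod2$. Now
\[
T(a^2)=T(e_0)+4u_\psi\cdot\tfrac{\lambda-1}2\equiv1+\tfrac{\lambda-1}2\pmod2 ,
\]
so Lemma \ref{parity} gives $\lambda\equiv(-1)^\eps\pmod4$. Replacing $a$ by $(1+cw)a$, with $c\in\OO$, multiplies $\lambda$ by $1+4(c+c^2)$. By Hensel's lemma $c+c^2$ takes all values in $\OO$. So we may assume $\lambda=(-1)^\eps$. With the matrix units chosen as above, $a$, $\beta$ and $\gamma$ have the stated form, and $\gamma^*=\gamma a$.

It remains to find $R_0$. Let $L\subseteq R_0$ be the $P$-span of $e_0$, $a$, $\beta\gamma$ and $a\beta\gamma$. The lattice $L^+$ has colength $2n-2$ in $\OO^4$, and $L^-$ has colength $2$ in $\OO^{2\times2}$. Since $L\cap KL^-=2L^-$, the colength of $L$ in $\OO^4\times\OO^{2\times2}$ is $2n+4$. A self-dual lattice has the same covolume, namely $\frac12(4n+4\cdot2)$. So $R_0=L$. Finally $w$ acts on $M$, $N$ and $R_0$ through the listed generators, because
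\begin{equation}\label{anti}
a\beta\gamma+\beta\gamma a=we_0+(1+\hat z)a\beta\gamma=we_0(e_0-a\beta\gamma)+2a\beta\gamma
\end{equation}
and $e_0-a\beta\gamma$ is a unit of $R_0$.
\end{proof}

We denote the order of Theorem \ref{two} by $\Lambda_\F$.

\begin{corollary}\label{twoMorita}
If $\ell(B)=2$, the basic order of $B$ is $\Lambda_\F$ or $\mu_0^-\Lambda_\F$, according as its decomposition matrix has shape {\rm I} or {\rm II}.
\end{corollary}
\begin{proof}
Shape III was excluded in Lemma \ref{R1}, and shape I is Theorem \ref{two}. Let the basic order $\Gamma$ have shape II. By Theorem \ref{Erdmann}, the left $e_1\ov\Gamma e_1$-module $e_1\ov\Gamma e_0$ is generated by $\gamma$ and $\gamma\alpha$. It is not cyclic, since its dimension $2s$ exceeds $\dim e_1\ov\Gamma e_1=s+1+r$. So $\mu_0^+$ replaces $P_0$ by a complex $P_0\to P_1^2$. The decomposition numbers of $\mu_0^+\Gamma$ are the absolute values of the entries of $\Phi_0-2\Phi_1$ and $\Phi_1$. This is shape I. Hence $\mu_0^+\Gamma\cong\Lambda_\F$ and $\Gamma\cong\mu_0^-\Lambda_\F$.
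\end{proof}

\begin{remark}\label{family}
Lemma \ref{parity} cannot be omitted. Let $r=0$ and $s\ge4$. For every $\xi\in\OO$, the element $a=(1,-1,1+\xi s,-1-\xi s)$ defines a symmetric order with the same form, decomposition matrix and lattice $H$ as $\Lambda_\F$, and hence the same center. The class of $\pm(1+\xi s)$ modulo $2s$ is an isomorphism invariant, so there are infinitely many such orders. Compare Lange's results as reported in \cite[\S3]{EEKLS}.
\end{remark}

\subsection{Blocks with Three Simple Modules}

Assume $\ell(B)=3$, and let $A$ be the algebra in Theorem \ref{Holm}. Put $m_{01}=s$, let $(m_{02},m_{12})$ be $(1,1)$, $(2,1)$ or $(2,2)$ for $r=0$, $1$ or $2$, and put $m_{ji}=m_{ij}$. The algebra $A$ is generated by idempotents $e_0,e_1,e_2$ and elements $x_{ij}\in e_iAe_j$ for $i\ne j$. We need the following consequences of its relations \cite{Erd,ZZ}, where $\{i,j,l\}=\{0,1,2\}$.
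\begin{enumerate}
\item[(a)] $e_iAe_j$ has the basis $(x_{ij}x_{ji})^mx_{ij}$, $0\le m<m_{ij}$. The algebra $e_iAe_i$ has dimension $m_{ij}+m_{il}$ and is generated by $x_{ij}x_{ji}$ and $x_{il}x_{li}$.
\item[(b)] $x_{ij}x_{ji}x_{il}=0=x_{li}x_{ij}x_{ji}$, so that $x_{ij}x_{ji}+x_{ji}x_{ij}$ is central.
\item[(c)] $x_{01}x_{12}x_{20}\neq0$ if and only if $r\ge1$, and $x_{02}x_{21}x_{10}\ne0$ if and only if $r=2$.
\end{enumerate}

\begin{thm}\label{three}
Let $\Lambda$ be a tilt of $B$ with $\ov\Lambda=A$. Up to an isomorphism preserving the numbering of the idempotents, $\Lambda$ depends only on $D$.
\end{thm}
\begin{proof}
Put $Z=Z(\Lambda)$ and $H=H(\Lambda)$. We have $\dim Z(A)=\dim Z(\ov B)=|X|$, so $Z$ maps onto $Z(A)$. By (a), (b) and Nakayama's lemma, $R_i=Ze_i$, and each $M_{ij}=e_i\Lambda e_j$ is a cyclic $Z$-module. In particular all decomposition numbers are $0$ or $1$.

\emph{The characters.} Suppose $m$ characters lie in all three $X_i$. By (a), there are $m_{ij}-m$ lying in $X_i$ and $X_j$ only, and $m$ lying in $X_i$ only. So $|X|=s+2+r+m$, and $m=1$. Let $\chi_*$ be the character in all $X_i$, and $\chi_i$ the one in $X_i$ only. Let $\omega$ stand for the $s-1$ characters in $X_0$ and $X_1$ only. If $m_{i2}=2$, let $\psi_i$ be the one in $X_i$ and $X_2$ only.

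Write $u=\sum\lambda_i\Phi_i$. Then $2m_{ij}(\lambda_i+\lambda_j)=T(e_i)+T(e_j)-T(e_l)\in\OO$, so the $\omega$ and the $\psi_i$ have positive height. By Theorem \ref{BO}(ii), the characters $\chi_0,\chi_1,\chi_2,\chi_*$ have height zero. The $\omega$ share a value of $u$, so they have height one, and the $\psi_i$ have height $n-2$.

Every character other than the $\omega$ is determined by its row, and so is Galois fixed. Hence the $\omega$ are the $\omega_\sigma$ of Lemma \ref{column} and one more, $\omega_0$. Orthogonality gives $a_0=\pm(1,1,1,-1)$ on $\chi_0,\chi_1,\chi_2,\chi_*$. Form $\Phi_0+\Phi_1+\Phi_2\mp d^x$ and replace $\sigma$ by $-\sigma$ if necessary. We find that $H$ contains the function $q$ with values $0$ at $\chi_i$, $4$ at $\chi_*$, $2-\sigma$ at $\omega_\sigma$, and $2$ at $\psi_i$.

\emph{The products $M_{ij}M_{ji}$.} Let $S_{ij}$ be the projection of $Z$ to $X_i\cap X_j$. Its dual is $I_{ij}=H\cap E_{X_i\cap X_j}$, which lies in $R_i$ by Lemma \ref{dual}(iii). If $x_{ij}$ generates $M_{ij}$, then $x_{ij}M_{ji}=I_{ij}$ by Lemma \ref{dual}(ii). We find a generator $p_{ij}=p_{ji}$ of each $S_{ij}$-module $I_{ij}$.

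If $m_{i2}=1$, take $p_{i2}=4s\one_{\chi_*}$. If $m_{i2}=2$, then $S_{i2}=\OO(1,1)+\OO(0,2^j)$ in the coordinates $\chi_*,\psi_i$, for some $j\ge1$. Its dual contains an element with value $2^{2-j}$ at $\psi_i$. This element vanishes at $\chi_i$, so it lies in the radical of $R_i$. Hence $j=1$, and $I_{i2}$ is generated by $p_{i2}=2s\one_{\chi_*}+2\cdot\one_{\psi_i}$.

Subtracting from $q$ the $r$ elements $p_{i2}$ of the second kind gives $p=p_{01}\in I_{01}$. Its values are $4-2sr$ at $\chi_*$ and $2-\sigma$ at $\omega_\sigma$. Let $g$ be its minimal polynomial on $X_0\cap X_1$. Match $\chi_*$ with $\sigma=-2$, and note that $8\mid2sr$. Then
\[
\nu\bigl(p_\chi\, g'(p_\chi)\bigr)=\nu(f'(\sigma))=-\nu(u_\chi)\qquad\text{for all }\chi\in X_0\cap X_1 .
\]
So the pairing between $\OO[p]\subseteq S_{01}$ and $p\,\OO[p]\subseteq I_{01}$ has unit determinant. Both inclusions are therefore equalities, and $p_{01}$ generates $I_{01}$.

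\emph{The triangles.} Choose generators $x_{01},x_{12},x_{20}$ of the corresponding $M_{ij}$. Then choose the generators $x_{10},x_{21},x_{02}$ such that $x_{ij}x_{ji}=p_{ij}$. Modulo $2$ these six elements differ from the generators of $A$ by central units. So together with the $e_i$ they generate $\Lambda$, and (c) applies to them. Write
\[
x_{01}x_{12}x_{20}=\theta\,\one_{\chi_*},\qquad x_{02}x_{21}x_{10}=\theta'\one_{\chi_*},\qquad\theta,\theta'\in K .
\]
Since $R_0\cap K\one_{\chi_*}=2^n\OO\one_{\chi_*}$, both scalars have valuation at least $n$. Equality holds exactly when the product is non-zero in $A$. Moreover $\theta\theta'$ is the value of $p_{01}p_{02}p_{12}$ at $\chi_*$, which has valuation $2n+2-r$. By (c), we get $\nu(\theta)=n+1$ if $r=0$, and $\nu(\theta)=n$ otherwise.

Rescaling $x_{01}$ and $x_{10}$ by inverse units makes $\theta$ a power of $2$. We can now choose matrix units in $K\Lambda$ so that all non-zero entries of $x_{01}$, $x_{12}$ and $x_{20}$ are $1$, except that $x_{20}$ has the entry $\theta$ at $\chi_*$. The other three generators are then determined by the $p_{ij}$.
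\end{proof}

\subsection{Explicit Computation of the Scalars}

We return to two simple modules. Put $\kappa=r+1$ for shape I and $\kappa=s$ for shape II. Consider the relation
\begin{equation}\label{alpha}
\alpha^2=\eps\bigl((\beta\gamma\alpha)^{\kappa-1}\beta\gamma+(\beta\gamma\alpha)^\kappa\bigr).
\end{equation}

\begin{thm}\label{scalars}
If $\ell(B)=2$, the basic algebra of $\ov B$ is given by the quiver in Theorem \ref{Erdmann}, by \eqref{alpha}, by $\alpha^2\beta=\gamma\alpha^2=0$ and $(\alpha\beta\gamma)^\kappa=(\beta\gamma\alpha)^\kappa$, and by the following relations:
\[
\begin{array}{ll}
\mathrm{I},\ r=0:&\gamma\beta=\beta\eta=\eta\gamma=0,\quad\eta^s=\gamma\alpha\beta;\\
\mathrm{I},\ r=1:&\gamma\beta=\eta^{s-1},\quad\beta\eta=\alpha\beta\gamma\alpha\beta,\quad\eta\gamma=\gamma\alpha\beta\gamma\alpha,\quad\beta\eta^2=\eta^2\gamma=0;\\
\mathrm{II},\ r=0:&\gamma\beta=0;\\
\mathrm{II},\ r=1:&\beta\gamma\beta=(\alpha\beta\gamma)^{s-1}\alpha\beta,\quad\gamma\beta\gamma=(\gamma\alpha\beta)^{s-1}\gamma\alpha,\quad(\alpha\beta\gamma)^s\alpha=0 .
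\end{array}
\]
In Erdmann's notation, blocks in the families $D(2A)$, $D(2B)$, $SD(2A)_1$ and $SD(2B)_2$ have $c=0$. Blocks in the families $SD(2A)_2$, $SD(2B)_1$, $Q(2A)$ and $Q(2B)_1$ have $c=1$, and $a=1$ where that parameter is used.
\end{thm}
\begin{proof}
The algebras so presented are in Erdmann's list. They are symmetric, have the Cartan matrix of the given shape, and have socle spanned by $(\beta\gamma\alpha)^\kappa$ and $(\gamma\alpha\beta)^\kappa$. It therefore suffices to find elements satisfying the relations for which the symmetrizing form is non-zero on $(\gamma\alpha\beta)^\kappa$. The resulting homomorphism is then injective on the socle, and so is bijective by dimension.

We start with $\Lambda_\F$, and take congruences modulo $2\Lambda_\F$. The polynomial $f(Y)/(Y^2-4)$ is odd and congruent to $Y^{s-1}$, and its value at $2$ is an odd multiple of $s$. Hence $g_1\equiv y^{s-1}$.

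\emph{Shape {\rm I}, $r=0$.} Take $\alpha=e_0-a$ and $\eta=y$. Then $\gamma\beta=2g_1$, $\beta y=(2,-2)$ and $y\gamma=(4s,4s)$ are all congruent to $0$, and $R_0$ is commutative. Next,
\[
\gamma\alpha\beta=2g_1-(1+\eps s)(2s,2s)\equiv(2s,2s)=yg_1\equiv\eta^s ,
\]
and $T$ takes a unit value on this element. Finally, $s\ge4$ if $\eps=1$, so
\[
\alpha^2\equiv a^2-e_0=\eps(1+s/2)(0,0,2s,2s)\equiv\eps\beta\gamma a\equiv\eps(\beta\gamma+\beta\gamma\alpha).
\]
The relations $\alpha^2\beta=\gamma\alpha^2=0$ follow from these.

\emph{Shape {\rm I}, $r=1$.} Put $p=\beta\gamma$, and note that $1+\hat z\equiv w$ and $w^2e_0\equiv0$. The matrices in Theorem \ref{two} and equation \eqref{anti} give
\begin{gather*}
\beta g_1\equiv0,\qquad\beta g_2\equiv w\beta,\qquad\beta y\equiv wa\beta,\qquad ap+pa\equiv w(e_0+ap),\\
g_1\gamma\equiv0,\qquad g_2\gamma\equiv w\gamma,\qquad y\gamma\equiv w\gamma a,\qquad a^2\equiv e_0+\eps we_0 .
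\end{gather*}
Take $\alpha=e_0+a+\eps p$ and $\eta=y+we_1$, and put $v=\gamma\alpha\beta$. Then $v\equiv g_1+g_2=(2s,0,2)$, so $T(v^2)$ is a unit. Also $\beta v\equiv w\beta$ and $v\gamma\equiv w\gamma$. Hence
\[
\beta\eta\equiv w\alpha\beta\equiv\alpha\beta v,\qquad\eta\gamma\equiv w\gamma\alpha\equiv v\gamma\alpha ,
\]
and $(\alpha\beta\gamma)^2\equiv\beta\eta\gamma\equiv(\beta\gamma\alpha)^2$. Since $yw=0$ and $w^3\equiv0$, we have $\eta^{s-1}\equiv y^{s-1}\equiv\gamma\beta$. Moreover $\beta\eta^2=4\beta$ and $\eta^2\gamma=4\gamma$. Finally $p^2\equiv0$, so
\[
\alpha^2\equiv\eps(we_0+ap+pa)\equiv\eps wap,\qquad
p\alpha p+(p\alpha)^2\equiv wp(e_0+\alpha)\equiv wpa\equiv wap .
\]
This gives \eqref{alpha}, and also $\alpha^2\beta\equiv\gamma\alpha^2\equiv0$.

\emph{Shape {\rm II}.} We work over $\ov{\Lambda_\F}$ and put $v=\gamma\alpha\beta$. The relations just proved give
\[
v\eta=\eta v=0,\qquad v^{r+1}=\eta^s,\qquad\beta\eta=r\alpha\beta v,\qquad\gamma\beta=r\eta^{s-1}.
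\]
By Corollary \ref{twoMorita} we must compute $\End(U_0\oplus U_1)$, where $U_1=P_1[1]$ and $U_0$ is the complex $P_1^2\to P_0$ with differential $\partial=[\beta\ \ \alpha\beta]$. Define chain maps by their components on the copies of $P_1$:
\[
\alpha'=\begin{bmatrix}0&0\\1&0\end{bmatrix}:U_0\to U_0,\qquad
\beta'=\begin{bmatrix}\eta\\ rv\end{bmatrix}:U_1\to U_0,\qquad
\gamma'=\begin{bmatrix}0&1\end{bmatrix}:U_0\to U_1 ,
\]
where $\alpha'$ acts as $\alpha$ on $P_0$. Then $\gamma'\alpha'\beta'=\eta$ and $\gamma'\beta'=rv$. So $(\gamma'\alpha'\beta')^s$ spans the socle of $\End(U_1)$, and the symmetrizing form is non-zero on it. Further,
\[
(\beta'\gamma'\alpha')^{s-1}\beta'\gamma'=\begin{bmatrix}0&\eta^s\\0&0\end{bmatrix},\quad
(\beta'\gamma'\alpha')^s=\begin{bmatrix}\eta^s&0\\0&0\end{bmatrix},\quad
(\alpha'\beta'\gamma')^s=\begin{bmatrix}0&0\\0&\eta^s\end{bmatrix}.
\]
The homotopy $[\eps v^r(\gamma+\gamma\alpha)\ \ \,0]^{\top}$ proves \eqref{alpha} for $\alpha',\beta',\gamma'$. The homotopy $[v^r\gamma\alpha\ \ \,v^r\gamma]^{\top}$ shows that $(\alpha'\beta'\gamma')^s=(\beta'\gamma'\alpha')^s$. The products $\alpha'^2\beta'$, $\gamma'\alpha'^2$ and $(\beta'\gamma'\alpha')^s\alpha'$ vanish already as chain maps.

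For $r=1$, both $\beta'\gamma'\beta'$ and $(\alpha'\beta'\gamma')^{s-1}\alpha'\beta'$ equal $[0\ \ \eta^s]^{\top}$. The maps $\gamma'\beta'\gamma'=[0\ \ v]$ and $(\gamma'\alpha'\beta')^{s-1}\gamma'\alpha'=[\eta^{s-1}\ \ 0]$ differ by the null-homotopic map $\gamma\partial$.
\end{proof}

\subsection{The Classification over $\OO$}

\begin{thm}\label{main}
Let $B$ and $B'$ be tame blocks, with defect groups $D$, $D'$ and fusion systems $\F$, $\F'$.
\begin{enumerate}
\item[(i)] The following are equivalent:
\begin{enumerate}
\item[(a)] there is an isomorphism $D\to D'$ carrying $\F$ to $\F'$;
\item[(b)] $B$ and $B'$ are derived equivalent;
\item[(c)] $\ov B$ and $\ov{B'}$ are derived equivalent.
\end{enumerate}
\item[(ii)] $B$ and $B'$ are Morita equivalent if and only if $\ov B$ and $\ov{B'}$ are.
\item[(iii)] If $\ell(B)=2$, then $B$ and $B'$ are Morita equivalent if and only if {\rm(a)} holds and their decomposition matrices agree up to permutations of rows and columns.
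\end{enumerate}
\end{thm}
\begin{proof}
(i) Theorem \ref{transfer} shows that (b) implies (c). A derived equivalence over $k$ preserves the type of the algebra, the largest elementary divisor $2^n$ of the Cartan matrix, the number of simple modules, and the dimension $s+3+r$ of the center. So (c) implies (a), by Theorems \ref{BO} and \ref{Erdmann}.

Assume (a). If $\ell(B)=1$, both blocks are Morita equivalent to $\OO D$ \cite{Puig}. If $\ell(B)=2$, both are derived equivalent to $\Lambda_\F$, by Corollary \ref{twoMorita}. If $\ell(B)=3$, then by Theorems \ref{Holm} and \ref{transfer} both have a tilt with reduction $A$. These tilts are isomorphic by Theorem \ref{three}.

(iii) This follows from (i) and Corollary \ref{twoMorita}.

(ii) Let $\Gamma$ and $\Gamma'$ be the basic orders, and suppose that $\ov\Gamma\cong\ov{\Gamma'}$. Then (a) holds, which settles the case $\ell(B)=1$. Shapes I and II have different Cartan matrices, so the case $\ell(B)=2$ follows from (iii).

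Let $\ell(B)=3$, and number the idempotents of $\Gamma$ and $\Gamma'$ compatibly with the isomorphism. By Theorems \ref{Holm} and \ref{connected}, there is a sequence $\mu$ of mutations with $\mu\ov\Gamma\cong A$. After renumbering, we may assume that this isomorphism preserves the numbering. By Remark \ref{mutation}, $\mu\Gamma$ and $\mu\Gamma'$ are tilts of $B$ and $B'$ with reduction $A$. By Theorem \ref{three} they are isomorphic as orders with numbered idempotents. Applying the inverse mutations gives $\Gamma\cong\Gamma'$.
\end{proof}

\begin{remark}
Theorem \ref{main} holds over every complete discrete valuation ring $\OO'$ of characteristic zero with residue field $k$. Indeed, blocks over $\OO'$ arise from blocks over $\OO$ by extension of scalars, and equivalences pass from $\OO$ to $\OO'$ and from $\OO'$ to $k$. For Klein four defect groups the corresponding statements follow from \cite{LinV4}.
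\end{remark}

\begin{corollary}
For each tame defect group there are only finitely many Morita equivalence classes of blocks over $\OO$. Every tame block over $\OO$ is Morita equivalent to its Frobenius twist.
\end{corollary}
\begin{proof}
By Erdmann's list and Theorem \ref{scalars}, there are finitely many possible basic algebras over $k$, and all are defined over $\mathbb F_2$. Now apply Theorem \ref{main}(ii).
\end{proof}

The last corollary is the only result here that depends on the classification of finite simple groups, and it does so only for three simple modules.

\begin{corollary}\label{principal}
Every block with generalized quaternion defect groups is Morita equivalent over $\OO$ to a principal block.
\end{corollary}
\begin{proof}
For one or three simple modules, see \cite[Proposition 3.1]{EEKLS}. For two simple modules we have $n\ge4$, and there is only one fusion system. Choose primes $q_\pm$ with $\nu(q_\pm\mp1)=n-2$. Consider the double covers of $\mathrm{PGL}_2(q_\pm)$ with Sylow $2$-subgroup $Q_{2^n}$. Their principal blocks have two simple modules, and have shape II for $q_+$ and shape I for $q_-$, as one reads off from the characters of degree $q_\pm\pm1$ of $\mathrm{PGL}_2(q_\pm)$. The claim follows from Theorem \ref{main}(iii).
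\end{proof}

\end{document}
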